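# Exponential mixing for singular-hyperbolic attracting sets without a smooth stable foliation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which physical measures of three-dimensional $C^2$ singular-hyperbolic attracting sets mix exponentially, excluding only transitive Anosov flows. No bunching or dissipativity is assumed. The only obstruction is a cross-section with locally constant return times. If the support contains an equilibrium, this obstruction forces a special saddle connection, and an example shows that it can occur. The results also hold in every dimension when three-dimensional volumes are contracted.

## 1. Introduction

Let $X$ be a $C^2$ vector field, with flow $\phi_t$, on a closed connected Riemannian manifold $M$ of dimension $d\ge3$. Let $\Lambda$ be a singular-hyperbolic attracting set. This means that its equilibria are hyperbolic and that there is a dominated splitting $T_\Lambda M=E^s\oplus E^{cu}$, where $E^s$ is uniformly contracted, $\dim E^{cu}=2$, and area in $E^{cu}$ is uniformly expanded.

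Let $\mu$ be an ergodic physical measure on $\Lambda$ and put $A=\operatorname{supp}\mu$. We call $\mu$ *exponentially mixing* if
$$|\mu(\psi\cdot\varphi\circ\phi_t)-\mu(\psi)\mu(\varphi)|\le Ce^{-ct}\|\varphi\|_{\rm Lip}\|\psi\|_{\rm Lip}\qquad(t\ge0).$$
By mollification, this is equivalent to the same property for any Hölder exponent.

### Previous results

Araújo–Varandas [AV] and Araújo–Melbourne [AM16], building on Dolgopyat [Do], proved exponential mixing for Lorenz attractors whose strong stable foliation is smooth ($C^{1+\alpha}$ suffices). Smoothness is also assumed in the uniformly hyperbolic results [ABV, BW].

Araújo–Trindade [AT] obtained exponential mixing for an open and dense subset of the *2-strongly dissipative* singular-hyperbolic attracting sets, whose foliation is $C^2$. They conjectured that smoothness is unnecessary (Conjecture 1). They also conjectured that uniform non-integrability always holds in the presence of a Lorenz-like equilibrium (Conjecture 2).

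Without smoothness, the best established rate is superpolynomial, on an open and dense set. This is due to Araújo–Melbourne [AM19]; see Li–Liu [LL] for other equilibrium states. Tsujii–Zhang [TZ] removed the smoothness assumption on the foliation for $C^\infty$ Anosov flows in dimension three.

The preprint [Ar1] announces $C^2$-open and $C^1$-dense exponential mixing without smoothness, and [Ar2] applies the same technique to hyperbolic attractors. The reduction in [Ar1] (version of September 2022, identity (2.3)) asserts that a roof function $r(x,y)$ is cohomologous to $r(x,0)$. Summing over a periodic orbit shows that this fails in general, so we do not use those statements. The correct quotient roof is only Hölder, and this is the difficulty treated here.

### New results

We assume

> **(H)** Either (a) $d=3$ and $A\ne M$, or (b) $\|\wedge^3D\phi_t\|<1$ on $A$ for some $t>0$.

If $d=3$, then (H) holds unless the flow is transitive Anosov. In every dimension, (b) follows from 2-strong dissipativity. Indeed, the estimates in [AT, §2.3] give $\chi_{d-2}+2\chi_d<0$ for the Lyapunov exponents $\chi_1\le\dots\le\chi_d$ of each ergodic measure on $\Lambda$.

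**Definition.** The measure $\mu$ is *integrable* if there are a smooth local cross-section $\Sigma$ meeting $A$ and a continuous $\chi:\Sigma\to\mathbb R$ with the following property: for every local return map $Q(z)=\phi_{T_Q(z)}z$ of $\Sigma$, the function $T_Q+\chi\circ Q-\chi$ is locally constant.

**Theorem A.** *Under (H), $\mu$ is exponentially mixing if and only if it is not integrable.*

**Theorem B.** *Assume (H), and suppose that $A$ contains an equilibrium and $\mu$ is not exponentially mixing. Then there are an equilibrium $\sigma\in A$ and a closed orbit $\Gamma\subset A$ such that a branch of the curve $W^u(\sigma)$ lies in $W^s(\Gamma)$, and $W^s(\Gamma)\cap A$ is not dense in $A$.*

Thus a three-dimensional singular-hyperbolic attractor with an equilibrium mixes exponentially if $X$ is Kupka–Smale, or if all its closed orbits have dense stable manifolds. The second case includes every $C^2$ geometric Lorenz attractor with a locally eventually onto Lorenz map, with no bunching condition on its eigenvalues.

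**Theorem C.** *Let $2\le r\le\infty$. Let $\mathcal V$ be an open set of $C^r$ vector fields with a common trapping region $U\neq M$ whose attracting set is singular-hyperbolic. Assume that $d=3$, or that (b) holds on these attracting sets. Then, for a $C^r$-open and dense subset of $\mathcal V$, all ergodic physical measures in $U$ are exponentially mixing.*

**Theorem D.** *There is a $C^\infty$ geometric Lorenz flow, with smooth strong stable foliation, whose physical measure has the equilibrium in its support and is not weakly mixing.*

Theorem C extends the main theorem of [AT] for ergodic measures. Theorem D disproves Conjecture 2 of [AT], and Theorem B is a corrected form of it. We do not settle the case $d\ge4$ without (b).

### Method

The stable slices of $A$ have dimension less than one. From this we deduce that the Hölder roof function has a Taylor expansion almost everywhere and has no "devil's staircase" part. We then follow Dolgopyat's strategy, using an $L^2$ transversality argument in the spirit of Tsujii [Ts] and [BW].

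We also borrow the growth lemma of [Ch], the weighted norms of [HM], the absence of stable arcs from [AAPP], and the use of the logarithmic singularity in [LMP].

The constants $C,c,\alpha,\varepsilon>0$ and $\theta\in(0,1)$ may change finitely many times.

## 2. A one-dimensional model

We use the following known facts.

* On a small trapping region $U$, the bundle $E^s$ extends to a Hölder, invariant, uniformly contracted bundle. It is tangent to an invariant Hölder foliation $W^{ss}$ with uniformly $C^2$ leaves. The holonomies are absolutely continuous. Their Jacobian is the limit of the ratio of the Jacobians of $\phi_t$ on the two transversals. See [HPS], [AM17] and [AM19, §§5–6].
* On $\Lambda$ we have $X\in E^{cu}$, and compact invariant subsets without equilibria are hyperbolic [MPP]. The measure $\mu$ is an SRB measure [AST, Theorem 1.7].
* (Keller [Ke].) A uniformly expanding interval map with finitely many branches and piecewise Hölder $1/|f'|$ has finitely many ergodic absolutely continuous invariant probabilities (acips). The Cesàro averages of the images of any density converge in $L^1$ to a combination of them. Their densities have bounded generalized variation, so each is bounded away from zero on some interval.

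Let $j^u$ be the infinitesimal growth rate of area on $TM/E^s$. It is Hölder on $U$, and Lipschitz along $W^{ss}$ and along orbits.

In case (a), let $j^s$ be the infinitesimal growth rate on $E^s$. In case (b), let $j^s=-j^u-c_0$, where $c_0>0$ satisfies $\|\wedge^3D\phi_t\|\le Ce^{-2c_0t}$ on $A$. Along orbits in $U$ we have $\int_0^tj^u\ge ct-C$ and $\int_0^tj^s\le C-ct$.

### 2.1. Sections and return map

We use a variant of the construction in [APPV, AM19]. Remove small neighbourhoods of the equilibria from $\Lambda$. Through each remaining point take a small smooth disc transverse to $X$, on which $X\notin E^s$.

The flow-saturated $W^{ss}$-leaves cut the disc into *leaves*. Choose a smooth map $y$ to $\mathbb R^{d-2}$ which is a coordinate on each leaf. Let $\pi$ be the projection along leaves onto the curve $\{y=0\}$, and define $S$ by
$$\phi_{S(z)}z\in W^{ss}_{\rm loc}(\pi z).$$
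We use the coordinates $(x,y)=(\pi z,y)$ and identify $x$ with $(x,0)$. The discs are so small that their flow boxes $|t|\le t_0$ are embedded and $|S|\le t_0/2$, for some $t_0\le1$.

For a Hölder function $g$ on $U$, the function
$$S_g(z)=\lim_{t\to\infty}\Big(\int_0^{t+S(z)}g(\phi_{t'}z)\,dt'-\int_0^tg(\phi_{t'}\pi z)\,dt'\Big)$$
is Hölder, by the usual Sinai–Bowen estimate. Also $S_1=S$, and $S_{j^u}$ is Lipschitz along leaves. With areas taken modulo $E^s$, the formula for the holonomy Jacobian gives
$$|d\pi_z(e)|=e^{S_{j^u}(z)}\,\frac{\operatorname{area}_z(X,e)}{\operatorname{area}_{\pi z}(X,\partial_x)}.\tag{1}$$
Hence the coordinates are $C^{1+\alpha}$, and the field $\partial_x$ is Lipschitz along leaves. Since $S$ is Hölder and uniformly $C^2$ in $y$, interpolation shows that $\partial_yS$ is Hölder.

Fix balls $B_0\Subset B$ about $y=0$. By uniform contraction we can take $B_0$ so small that the following holds. If a flow holonomy of time $\ge-1$ takes one point of $\{x\}\times B_0$ into $\{x'\}\times B_0$, then it takes $\{x\}\times\bar B_0$ into $\{x'\}\times B$.

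Choose finitely many sections $I_i\times B$, with $|I_i|\le1$, such that the flow boxes of the sets $I_i\times B_0$ cover the retained part of $\Lambda$. Let $I$ be the disjoint union of the open intervals $I_i$. Fix a large $T_0$, and let $x\in\bar I$.

* Suppose the orbit of $x$ does not converge to an equilibrium. Then it crosses a compact subset of $I\times B_0$ at arbitrarily large times. At a late crossing, all leaves near $x$ land in a compact subset of $I\times B_0$.
* Suppose it converges to an equilibrium $\sigma$. Since $X(x)\notin E^s$, the eigenvalues on $E^{cu}_\sigma$ are $\kappa>0$ and $-\beta\kappa$, with $0<\beta<1$. The hypersurface $W^s(\sigma)$ contains the leaf of $x$ and is transverse to $I$. Nearby leaves follow one of the two branches of $W^u(\sigma)$. We stop them at a chosen crossing of that branch with $I\times B_0$.

Compactness gives a finite set $\mathcal D\supset\partial I$ and a map
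$$P:(I\setminus\mathcal D)\times B\to I\times B_0,\qquad P(x,y)=\phi_{T(x,y)}(x,y)=(fx,G(x,y)),\qquad T\ge T_0 .$$
It extends smoothly from each side across each point of $\mathcal D$, except at some points of the second type, which we call *singular*. Let $\delta(x)$ be the minimum of $1$ and the distance from $x$ to the singular points.

By the definition of $S_g$, the quantity
$$\hat g(x)=\int_0^{T(z)}g(\phi_tz)\,dt+S_g(Pz)-S_g(z)$$
depends only on $x=\pi z$. Put $\tau=\hat1$ and $\lambda=\exp\widehat{j^s}$. In particular,
$$\tau(\pi z)=T(z)+S(Pz)-S(z),\qquad \phi_{\tau(x)}x\in W^{ss}_{\rm loc}(fx).\tag{2}$$
By (1), $\log|f'|$ and $\widehat{j^u}$ differ by the coboundary of a Hölder function. For large $T_0$ we therefore have
$$\tau\ge1,\quad |f'|\ge16,\quad\lambda\le\tfrac1{16},\quad\|\partial_yG\|\le\tfrac12,\quad\tau\asymp\log|f'|\asymp\log(1/\lambda).$$
Write $\tau_n=\sum_{k<n}\tau\circ f^k$, $\lambda_n=\prod_{k<n}\lambda\circ f^k$ and $P^n=(f^n,G_n)$.

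**Lemma 1.** *Let $x,x'$ lie in one component of $I\setminus\mathcal D$, with $|x'-x|\le\delta(x)/2$. Put $\delta=\delta(x)$ and $H=(T,G)$.*

1. *The functions $\delta\,\partial_xH$ and $\partial_yH$ are bounded. Their values at $(x,y)$ and $(x',y')$ differ by at most $C(|x'-x|/\delta)^\alpha+C|y'-y|$.*
2. *For Hölder $g$ we have $|\hat g(x')-\hat g(x)|\le C(|x'-x|/\delta)^\alpha$. Near a singular point, $\hat g=g(\sigma)\kappa^{-1}\log(1/\delta)+O(1)$, and so $|f'|\asymp\delta^{\beta-1}$.*

*Proof.* Away from the singular points, $T$ is bounded and the claims follow from the regularity of the coordinates.

Near a singular point let $z=(x,y)$, and put $e(t)=e^{-ct}+e^{-c(T-t)}$. Then $\operatorname{dist}(\phi_tz,\sigma)\le Ce(t)$ for $0\le t\le T$. Since $\int_0^Te\le C$ and $\kappa$ is the simple leading eigenvalue, Gronwall's inequality gives $\|D\phi_t\|\le Ce^{\kappa t}$ on every subsegment of this orbit.

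A $C^2$ defining function of $W^s_{\rm loc}(\sigma)$ is multiplied under $\phi_1$ by $e^\kappa+O(\operatorname{dist}(\cdot,\sigma))$. Hence $e^{\kappa T}\asymp1/\delta$.

Let $z'=(x',y')$ and $\Delta=|x'-x|/\delta+|y'-y|$. Use the derivative bound to change $x$, and use stable contraction and a time shift of size $O(|y'-y|)$ to change $y$. This gives
$$\operatorname{dist}(\phi_tz,\phi_tz')\le C\Delta e(t),\qquad|T(z')-T(z)|\le C\Delta .$$
Part 2 follows by integrating along the orbits.

Since $DX$ is Lipschitz, variation of constants gives, in charts,
$$\|D\phi_{T(z)}(z)-D\phi_{T(z')}(z')\|\le C\Delta/\delta .$$
Now $\partial_xH$ is a linear function of $D\phi_{T(z)}(z)\partial_x$, with coefficients that are $C^1$ in $Pz$. This proves the claims about $\partial_xH$.

The Lipschitz bound in $y$ for $\partial_xH$ gives the same Lipschitz bound in $x$ for $\partial_yH$. Finally, $H$ is uniformly $C^2$ in $y$, by (2) and the uniform $C^2$ bounds for $\phi_t|W^{ss}_{\rm loc}$. ∎

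In particular $1/|f'|$ is piecewise Hölder, so Keller's theorem applies.

### 2.2. Inducing

Near each singular point, cut $I\setminus\mathcal D$ further at the distances $k^{-q}$, $k\ge k_0$. Call the resulting partition $\mathcal P$. Give $J\in\mathcal P$ the weight
$$\varpi(J)=\sup_J\max(|f'|^{-1},\lambda)^{1/2}\le1/4.$$
By Lemma 1, for large $q$ and $k_0$ the new small intervals have total weight at most $1/4$. So there is $\delta_0>0$ such that
$$\sum_{J\cap W\ne\emptyset}\varpi(J)\le\tfrac34\quad\text{for every interval $W$ with }|W|\le\delta_0.\tag{3}$$
Call an interval *long* if its length exceeds $\delta_0$. Within one element of $\mathcal P$,
$$|x'-x|/\delta(x)\le C|x'-x|^{1/(q+1)}.\tag{4}$$

A *branch* of order $n$ is the inverse $h$ of $f^n|J$, where $J$ is an open interval and each of $J,\dots,f^{n-1}J$ lies in one element of $\mathcal P$. By (4), Lemma 1 and expansion, the functions $\log|h'|$, $\log\lambda_n\circ h$ and $\tau_n\circ h$ have Hölder seminorms bounded uniformly over all branches. We call this *bounded distortion*.

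For an open interval $W$ let $O_W=\bigcup_{n\ge0}f^nW$, with iterates taken where defined. This open set has finitely many components. To see this, let $l$ be the minimum of $|W|$ and the lengths of the finitely many components of $O_W\setminus\mathcal D$ with an endpoint in $\mathcal D$. Induction on the first $n$ for which a component of $O_W$ meets $f^nW$ shows that every component has length at least $l$.

Let $\nu$ be an ergodic acip, and put $O=O_W$ for an interval $W$ on which its density is bounded away from zero. Then $\nu$ is equivalent to Lebesgue measure on $O$.

**Lemma 2.** *For almost every $x_0\in O$ and all sufficiently small open intervals $x_0\in Y\Subset Y'$, there are branches $h_a:Y'\to Y$ of positive order such that the intervals $h_a(Y)$ partition $Y$ mod $0$, and $\sum_a|h_a(Y)|^{1-\varepsilon}<\infty$.*

*Proof.* Divide $O$ into finitely many grid intervals of length at most $\delta_0/10$. For each grid interval, the domains of the branches with image in it cover almost all of $O$, by ergodicity. So for almost every $x_0$ and small $Y'$, each grid interval contains the image of $Y'$ under some branch. Fix these finitely many branches, and require $|Y'|\le\delta_0$.

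A *round* applied to an interval is the following procedure. Iterate the interval, cutting by $\mathcal P$, and halt each piece as soon as its image is long. By (3), the pieces $J$ created at step $n$ satisfy $\sum|J|^{1/2}\le(3/4)^n$. So almost every point halts, and the halted pieces satisfy $\sum|J|^{1/2}\le4$.

Each long image has a grid interval in its middle third. Retire the copy of $Y$ in that grid interval. Start new rounds with the two remaining intervals, which have length at least $\delta_0/3$.

Begin with $Y$ and pull all pieces back to $Y$. The retired pieces are the intervals $h_a(Y)$. By bounded distortion, each round retires a fixed proportion of what remains, and multiplies $\sum|J|^{1/2}$ by at most a constant. So the pieces retired in round $m$ satisfy $\sum|J|\le C\theta^m$ and $\sum|J|^{1/2}\le C^m$. Hölder's inequality completes the proof. ∎

We call this structure a *tower*. For a word $w=a_1\cdots a_m$ put
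$$h_w=h_{a_1}\circ\dots\circ h_{a_m},\qquad J_w=h_w(Y),\qquad\rho_w=\tau_n\circ h_w,$$
where $n$ is the order of $h_w$. Then $\rho_{vw}=\rho_v\circ h_w+\rho_w$.

On $J_a$ put $F=h_a^{-1}$ and $r=\rho_a\circ F$, and let $r_m=\sum_{k<m}r\circ F^k$. The full-branch expanding map $F$ has an ergodic invariant Hölder density $\xi$, bounded away from zero. Since $r\le C\log|F'|$, Lemma 2 gives
$$\sum_a|J_a|e^{\varepsilon\sup\rho_a}<\infty.\tag{5}$$
In particular $\liminf\tau_n/n<\infty$ almost everywhere on $Y$, so $\tau\in L^1(\nu)$.

We now choose $\nu$. The basin of $\mu$ is saturated by orbits and strong stable leaves, so it meets $I$ in an $f$-invariant set of positive length. By Keller's theorem, some ergodic acip $\nu$ is carried by this set. Thus **almost every point of $O$ lies in the basin of $\mu$**.

### 2.3. Thinness of the stable slices

Let $\mathcal P_n$ be the family of maximal open intervals $J\subset O$ such that each of $J,\dots,f^{n-1}J$ lies in one element of $\mathcal P$. Put $\lambda(J)=\sup_J\lambda_n$. The next lemma is the only use of (H).

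**Lemma 3.** *Every leaf over $\bar O$ meets $A$, and $\|\partial_yG_n(x,\cdot)\|\le C\lambda_n(x)$ for $x\in O$. Moreover, for some $\gamma\in(\frac12,1)$,*
$$\sum_{n\ge0}\sum_{J\in\mathcal P_n}\lambda(J)^\gamma<\infty.\tag{6}$$

*Proof.* For any interval $J\subset O$, the orbit of a $\nu$-typical point spends a positive proportion of time in the closed flow box of $J\times B_0$. So this box meets $A$. The first claim follows by compactness. In particular, orbits starting in $O\times B$ approach $A$ uniformly and exponentially fast along $W^{ss}$.

Along these orbits, $\|D\phi_t|E^s\|\le C\exp\int_0^tj^s$. This is clear in case (a). In case (b) it follows from
$$\|D\phi_t|E^s\|\exp\int_0^tj^u\le\|\wedge^3D\phi_t\|\le Ce^{-c_0t}.$$
This proves the second claim.

Put $\mathcal J(t,x)=\exp\int_0^t(j^s+j^u)(\phi_{t'}x)\,dt'$. We claim that
$$\int_O\mathcal J(t,x)\,dx\le Ce^{-ct}.\tag{7}$$
In case (b) this is immediate, so assume (a).

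*The set $A$ contains no strong stable arc.* Suppose it does, and let
$$A'=\{p\in A:\ W^{ss}_{\rm loc}(\phi_tp)\subset A\text{ for all }t\in\mathbb R\}.$$
This set is compact, invariant and saturated by strong stable leaves. It is nonempty, since it contains the backward limit set of an interior point of the arc. It contains no equilibrium, since $X$ would lie in $E^s\cap E^{cu}=0$ along the strong stable leaf of that equilibrium.

So $A'$ is hyperbolic, and its local unstable manifolds fill a neighbourhood of it. This neighbourhood has positive $\mu$-measure, and its points converge to $A'$ in backward time. Recurrence and ergodicity give $A'=A$. A hyperbolic support of an SRB measure contains its unstable manifolds. Hence $A$ is open and $A=M$, a contradiction.

By compactness, every strong stable arc of a fixed small length has a definite subarc disjoint from $A$. Flow shorter arcs meeting $A$ backwards to that length, and use bounded distortion along $W^{ss}$. It follows that every short strong stable arc has a subarc of relative length $c$ disjoint from $A$.

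Iterating this porosity, the $\eta$-neighbourhood of $A$ within a local strong stable leaf has length at most $C\eta^c$. By absolute continuity, the union of these neighbourhoods has volume at most $C\eta^c$. So the image under $\phi_t$ of the flow box of $O\times B$ has volume at most $Ce^{-ct}$. Since $\mathcal J(t,x)=\det D\phi_t(x)$, and this determinant has bounded distortion along leaves, (7) follows.

Now $\lambda_n(x)|(f^n)'(x)|\asymp\mathcal J(\tau_n(x),x)$. Also $\tau\ge1$ and $\log(1/\lambda_n)\le C\tau_n$. For $\gamma$ close to $1$, (7) therefore gives
$$\sum_n\int_O\lambda_n^\gamma|(f^n)'|\,dx\le C\int_0^\infty\!\!\int_O\mathcal J(t,x)e^{C(1-\gamma)t}\,dx\,dt<\infty .$$
By bounded distortion, this bounds the part of (6) in which $f^nJ$ is long.

Assign each other $J\in\mathcal P_n$ to its last ancestor $J'\in\mathcal P_k$ for which $f^kJ'$ is long or $k=0$. By (3) and $\sum_{\mathcal P}\varpi<\infty$, the elements of $\mathcal P_n$ assigned to $J'$ contribute at most $C(3/4)^{n-k}\lambda(J')^\gamma$. Summing proves (6). ∎

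## 3. Pointwise regularity of the roof

Cut each $J\in\mathcal P_n$ at the points of $f^{-n}\mathcal D$. This gives a family $\mathcal R_n$ which still satisfies (6). Let $\ell_n(x)$ be the distance from $x$ to the boundary of its element of $\mathcal R_n$, and define
$$K(x)=\sup_{n\ge0}\frac{\lambda_n(x)^\gamma}{\ell_n(x)}\ge1 .$$
Put $K=\infty$ on the countable set of cut points. By (6),
$$\operatorname{Leb}\{K>R\}\le C/R.\tag{8}$$

Call a function $\Psi$ on an interval in $O$ *admissible* if
$$\Psi(x)=\psi(x)+S(x,y(x)),$$
where $\psi$ and the $B$-valued function $y$ are $C^{1+\alpha}$. The constants below depend on $\Psi$ only through the $C^\alpha$ norms of $\psi'$ and $y'$.

**Proposition 4.**

1. *If $\Psi$ is admissible and $K(x)<\infty$, then $\Psi'(x)$ exists and*
$$|\Psi(x')-\Psi(x)-\Psi'(x)(x'-x)|\le C\big(K(x)|x'-x|\big)^{1+\varepsilon}.\tag{9}$$
2. *A linear combination of admissible functions whose derivative vanishes almost everywhere is constant.*

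*Proof.* Define
$$E(x,x';y,\tilde y)=S(x',y)-S(x,y)-S(x',\tilde y)+S(x,\tilde y).$$
Since $S(\cdot,0)=0$, the difference $\Psi(x')-\Psi(x)$ equals $E(x,x';y(x),0)$, plus a linear term in $x'-x$ with bounded coefficient, plus $O(|x'-x|^{1+\alpha})$. So it suffices to estimate $E$.

If $x,x'$ lie in one component of $I\setminus\mathcal D$, then (2) gives
$$E(x,x';y,\tilde y)=Z(x,x',y)-Z(x,x',\tilde y)+E\big(fx,fx';G(x,y),G(x,\tilde y)\big),\tag{10}$$
where
$$Z(x,x',y)=\int_x^{x'}\big[\partial_xT(p,y)+\partial_yS(fx',G(p,y))\,\partial_xG(p,y)\big]\,dp .$$
Let $Z_1(x,y)$ be the integrand at $p=x'=x$. By Lemma 1, when $|x'-x|\le\delta(x)/2$ the integrand is Lipschitz in $y$ with constant $C/\delta(x)$, and
$$Z(x,x',y)=Z_1(x,y)(x'-x)+O\big((|x'-x|/\delta(x))^{1+\alpha}\big).$$

Let $x$ not be a cut point. Put $x_k=f^kx$, $x_k'=f^kx'$, $y_k=G_k(x,y)$, $\tilde y_k=G_k(x,\tilde y)$ and $z_k=|x'-x|/\ell_k(x)$. Below, $\lambda_k$ and $\ell_k$ are evaluated at $x$. By Lemma 3 and bounded distortion,
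$$|y_k-\tilde y_k|\le C\lambda_k,\qquad|(f^k)'(x)|\,\ell_k\le C\delta(x_k).$$

Let $n$ be the first index with $z_n>c_1$, where $c_1$ is a small constant. For $k<n$ we have $|x_k'-x_k|\le Cz_k\delta(x_k)\le\delta(x_k)/2$ and
$$x_k'-x_k=(f^k)'(x)(x'-x)\big(1+O(z_k^\alpha)\big).$$

Apply (10) $n$ times. The remainder is $O(\lambda_n)$, because $S$ is Lipschitz in $y$. The $k$-th term is $O(\lambda_kz_k)$. It also equals $e_k(x'-x)+O(z_k^{1+\alpha})$, where
$$e_k=(f^k)'(x)\big[Z_1(x_k,y_k)-Z_1(x_k,\tilde y_k)\big],\qquad|e_k|\le C\lambda_k/\ell_k .$$
The first estimate gives
$$|\Psi(x')-\Psi(x)|\le C\sum_{k\ge0}\lambda_k\min(1,z_k).\tag{11}$$

Suppose $K(x)<\infty$. Then $\sum e_k$ converges. For $k<n$ use
$$\min(\lambda_kz_k,z_k^{1+\alpha})\le\lambda_k^{1-\varepsilon/\alpha}z_k^{1+\varepsilon},$$
and for $k\ge n$ use $z_k>c_1$. We obtain
$$\Big|E-(x'-x)\sum_{k\ge0}e_k\Big|\le C\sum_{k\ge0}\lambda_k^{1-\varepsilon/\alpha}z_k^{1+\varepsilon}\le C\big(K(x)|x'-x|\big)^{1+\varepsilon}\sum_{k\ge0}\lambda_k^{1-\varepsilon/\alpha-\gamma(1+\varepsilon)}.$$
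The last exponent is positive for small $\varepsilon$, and $\lambda_k\le16^{-k}$. This proves part 1.

Let $\Psi$ be as in part 2. It still satisfies (11). It is differentiable at every point of $\{K<\infty\}$, so the image of this set has measure at most $\int|\Psi'|=0$.

Now suppose that $K(x)=\infty$ and $x$ is not a cut point. There are infinitely many $n$ such that $\lambda_k^\gamma/\ell_k\le\lambda_n^\gamma/\ell_n$ for all $k\le n$. For such an $n$, let $x'$ be the nearest endpoint of the element $J\in\mathcal R_n$ containing $x$. By (11),
$$|\Psi(x')-\Psi(x)|\le C\sum_{k\le n}\lambda_k^{1-\gamma}\lambda_n^\gamma+C\sum_{k>n}\lambda_k\le C\lambda(J)^\gamma .$$
Thus $\Psi(x)$ lies in infinitely many members of a fixed family of intervals, whose total length is finite by (6). By the Borel–Cantelli lemma, $\Psi(\{K=\infty\})$ is null.

So the continuous function $\Psi$ has null range, and is therefore constant. ∎

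**Lemma 5.** *The functions $\rho_w$ are admissible on $Y'$, with uniform constants and with $y(x)\in B_0$.*

*Proof.* Let $h_w$ have order $n$, and write $P^k(h_wx,0)=(x_k(x),y_k(x))$. By (2),
$$\rho_w(x)=\sum_{k<n}T(x_k(x),y_k(x))+S(x,y_n(x)).$$
Let $\delta_k=\inf\delta\circ x_k$. Bounded distortion and (4) give $\|x_k'\|_{C^\alpha}\le C\theta^{n-k}\delta_k$ for $k<n$. By Lemma 1, the functions $\delta_k\partial_xH(x_k,y_k)$ and $\partial_yH(x_k,y_k)$ are bounded, with $C^\alpha$ norms at most $C(1+|y_k'|_\infty)$.

We have $y_0=0$ and $y_{k+1}'=\partial_xG\,x_k'+\partial_yG\,y_k'$, with $\|\partial_yG\|\le1/2$. Induction gives first $|y_k'|_\infty\le C\theta^{n-k}$, and then $\|y_k'\|_{C^\alpha}\le C\theta^{n-k}$. So the derivative of $T(x_k,y_k)$ has $C^\alpha$ norm at most $C\theta^{n-k}$, which is summable in $k$. ∎

For a left-infinite word $\omega$, let $\omega_m$ consist of its last $m$ letters, and put
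$$\Theta_\omega=\lim_{m\to\infty}\big(\rho_{\omega_m}-\rho_{\omega_m}(x_0)\big).$$
The convergence is uniform on $Y'$, because
$$\operatorname{osc}(\rho_{vw}-\rho_w)=\operatorname{osc}(\rho_v\circ h_w)\le C\theta^{|w|}.\tag{12}$$
By Lemma 5 and the Arzelà–Ascoli theorem, $\Theta_\omega$ is admissible with $y(x)\in\bar B_0$.

Call the tower *degenerate* if all the functions $\Theta_\omega$ agree on $Y$.

## 4. A nondegenerate tower gives exponential mixing

In this section the tower is nondegenerate. Put
$$p_w(x)=|h_w'(x)|\,\xi(h_wx)/\xi(x)\asymp|J_w|.$$
Then $\sum_{|w|=m}p_w=1$ and $p_{vw}(x)=p_v(h_wx)p_w(x)$.

### 4.1. Non-concentration of slopes

**Proposition 6.** *Let $x\in Y$ with $K(x)<\infty$, and let $t\in\mathbb R$, $0<\eta<1$ and $n\ge\log(1/\eta)$. Then*
$$\sum_{|w|=n,\ |\rho_w'(x)-t|\le\eta}p_w(x)\le CK(x)^{1/2}\eta^c .$$

*Proof.* **Step 1: a drift inequality.** Let $h_w$ have order $N$. Put $k_w=\inf_{J_w}K$ and $m_w=\sup_{J_w}\lambda_N^\gamma/|J_w|$. On $J_w$ we have $\ell_N\le C|J_w|$, so $m_w\le Ck_w$.

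For $k<N$, one element of $\mathcal R_k$ contains $h_w(Y')$. So $\ell_k$ and $\lambda_k$ vary on $J_w$ by bounded factors. For $k\ge N$, bounded distortion gives $\ell_k(h_wx)\ge c|J_w|\ell_{k-N}(x)$. Hence, for $x\in Y$,
$$K(h_wx)\le Ck_w+Cm_wK(x)\le Ck_wK(x).\tag{13}$$

Put $V=K^{1/2}$, which is integrable by (8). Then $\sum_{|w|=L}|J_w|k_w^{1/2}\le\int V$. By Cauchy–Schwarz,
$$\sum_{|w|=L}|J_w|m_w^{1/2}\le\Big(\sum_{|w|=L}|J_w|m_w\Big)^{1/2}.$$
The last sum is at most a tail of (6), because an element of $\mathcal P_N$ contains at most one interval mapped onto $Y$ by $f^N$. So there is $R$ such that, for all large $L$,
$$\sum_{|w|=L}p_w(x)V(h_wx)\le\tfrac14R+\tfrac14V(x).\tag{14}$$

**Step 2: separation.** We find $\eta_0>0$ and two words $w_1,w_2$, of the same arbitrarily large length $L$, such that
$$|\rho_{v_1w_1}'(x)-\rho_{v_2w_2}'(x)|>2\eta_0\quad\text{for all words $v_1,v_2$, whenever }V(x)\le R.\tag{15}$$

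Some $\Psi=\Theta_\omega-\Theta_{\omega'}$ is nonconstant on $Y$. By Proposition 4(2), there is $x_*\in Y$ with an infinite $F$-itinerary, $K(x_*)<\infty$ and $D:=|\Psi'(x_*)|>0$. Let $w$ be an initial word of this itinerary. If $V(x)\le R$, then (13) gives $K(h_wx)\le CK(x_*)R^2$, uniformly in $w$.

Put $\Psi_1=\rho_{v_1\omega_m}-\rho_{v_2\omega'_m}$. We make three choices, in this order.

1. By (9), fix a small step $l$ such that $\Psi'(x_*)$ and $\Psi_1'(h_wx)$ are within $D/8$ of the corresponding difference quotients of step $l$.
2. By (12), take $m$ so large that the difference quotients of $\Psi_1$ and $\Psi$ differ by at most $D/8$.
3. Take $w$ so long that the difference quotient of $\Psi$ varies by at most $D/8$ on $J_w$.

Then $|\Psi_1'(h_wx)|\ge D/2$. So (15) holds with $w_1=\omega_mw$, $w_2=\omega_m'w$ and $\eta_0=\frac D8\inf|h_w'|$.

**Step 3: counting.** Put $W=R'+V$, with $R'$ large. There is $\theta<1$ such that
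$$\sum p_w(x)W(h_wx)\le\theta W(x).\tag{16}$$
Here the sum is over all words of length $L$ if $V(x)>R$, and omits either $w_1$ or $w_2$ if $V(x)\le R$. Indeed, by (14) the sum is at most $R'+V(x)/2$ in the first case. In the second it is at most $(1-p_0)R'+R/2$, where $p_0=\min_i\inf p_{w_i}>0$.

Fix $x,t,\eta,n$. Call a word $w$ of length $kL\le n$ *live* if $|h_w'(x)|\ge\eta/\eta_0$ and some word $vw$ of length $n$ satisfies $|\rho_{vw}'(x)-t|\le\eta$. Deleting the first $L$ letters of a live word leaves a live word.

If $w$ is live and $V(h_wx)\le R$, then $w_1w$ and $w_2w$ are not both live, by (15) and the chain rule. So (16) gives
$$\sum_{|w|=kL,\ w\text{ live}}p_w(x)W(h_wx)\le\theta^kW(x).$$
By Lemma 2 and Markov's inequality, the words of length $kL$ with $|h_w'(x)|<\eta/\eta_0$ have total weight at most $C^{k+1}\eta^\varepsilon$. The sum in the proposition is therefore at most $\theta^kW(x)+C^{k+1}\eta^\varepsilon$. Take $k=\lfloor c\log(1/\eta)\rfloor$ with $c$ small. ∎

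### 4.2. The resolvent bound

Define
$$\mathcal L_sg=\sum_ae^{-s\rho_a}|h_a'|\,g\circ h_a .$$
By (5), this is an analytic family of operators on $C^\alpha(\bar Y)$ for $\operatorname{Re}s>-\varepsilon$. For $|b|\ge1$ put $\|g\|_b=|g|_\infty+|g|_\alpha/|b|$. Bounded distortion and the spectral gap of $\mathcal L_0$ give the standard estimates
$$\begin{gathered}|\mathcal L_{ib}^ng|_\infty\le C|g|_\infty,\qquad|\mathcal L_{ib}^ng|_\alpha\le C|b||g|_\infty+C\theta^n|g|_\alpha,\\ |\mathcal L_{ib}^ng|\le\mathcal L_0^n|g|\le C\|g\|_{L^1}+C\theta^n\|g\|_{C^\alpha}.\end{gathered}\tag{17}$$

**Proposition 7.** *On a strip $|\operatorname{Re}s|\le\varepsilon$, the operator $(1-\mathcal L_s)^{-1}$ is analytic apart from a simple pole at $0$. Its norm grows at most polynomially in $|\operatorname{Im}s|$.*

*Proof.* Let $|b|$ be large, $\|g\|_b\le1$, and $n\ge C_1\log|b|$ with $C_1$ large. We first prove that
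$$\|\mathcal L_{ib}^ng\|_{L^2}^2\le C|b|^{-c}.\tag{18}$$

Put $\zeta=\varepsilon/8$, with $\varepsilon\le1$ as in (9), and put $l=|b|^{\zeta-1}$. Up to an error $O(l)$, the left side of (18) is the integral, over those $x$ with $[x,x+l]\subset Y$, of
$$\sum_{|v|=|w|=n}\frac1l\int_x^{x+l}e^{-ib(\rho_v-\rho_w)}\,|h_v'||h_w'|\,(g\circ h_v)\,\overline{(g\circ h_w)} .$$
This expression is bounded. By (8), the points with $K(x)>|b|^\zeta$ contribute $O(|b|^{-\zeta})$.

At the other points, (9) lets us replace the phase by its linearization at $x$, with error at most $C|b|(|b|^\zeta l)^{1+\varepsilon}\le C|b|^{-\varepsilon/2}$. We can also freeze the amplitudes at $x$, with total error $O(l^\alpha+|b|\theta^n)$.

If $|\rho_v'(x)-\rho_w'(x)|>|b|^{-\zeta/2}$, the average of the linearized exponential has modulus at most $2|b|^{-\zeta/2}$. By Proposition 6, the remaining pairs have total weight at most $CK(x)^{1/2}|b|^{-c}$. Integrating in $x$ proves (18).

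Apply the last estimate in (17) for the next $n$ iterates, and the first two for $n$ more. This gives $\|\mathcal L_{ib}^{3n}\|_b\le C|b|^{-c}$.

Take $n=\lceil2C_1\log|b|\rceil$ and a disc of fixed small radius about $ib$. The subharmonic function $\log\|\mathcal L_s^{3n}\|_b$ is at most $-c\log|b|$ on the vertical diameter. It is at most $C\log|b|$ on the whole disc, since $\|\mathcal L_s\|_b\le C$ there.

By the two-constants theorem, $\|\mathcal L_s^{3n}\|_b\le1/2$ on a smaller disc whose radius is independent of $b$. On that disc, $\|(1-\mathcal L_s)^{-1}\|_b\le|b|^C$.

It remains to treat bounded $b$. The operator $\mathcal L_{ib}$ has essential spectral radius less than one. If $\mathcal L_{ib}g=g\ne0$, equality in the triangle inequality shows that $g$ is a multiple of $\xi g_0$, where $|g_0|=1$ and $e^{-ib\rho_a}g_0\circ h_a=g_0$ for all $a$. Then $\xi g_0^k$ is fixed by $\mathcal L_{ikb}$ for every $k$, which forces $b=0$.

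At $s=0$ the eigenvalue $1$ is simple, and its derivative in $s$ is $-\int r\xi\ne0$. So the pole is simple. ∎

### 4.3. Decay of correlations

Let $\|\varphi\|_*$ be the sum of $|\varphi|_\infty$ and the Lipschitz constants of $\varphi$ along local strong stable leaves and in flow time, on $U$. We claim that
$$\Big|\int_Yg(x)\varphi(\phi_tx)\,dx-\mu(\varphi)\int_Yg\Big|\le Ce^{-ct}\|g\|_{C^\alpha}\|\varphi\|_*\tag{19}$$
for continuous $\varphi$. Normalize both norms to be $1$, and call the first integral $\Phi(t)$.

For $L\ge0$ put
$$\Phi_L(t)=\int_Yg(x)\,\varphi\big(\phi_{L+t-r_n(x)}F^nx\big)\,dx,\qquad\text{where }r_n(x)\le t<r_{n+1}(x).$$
By (2) and stable contraction, $|\Phi_L(t)-\Phi(t+L)|\le Ce^{-cL}$. The Laplace transform of $\Phi_L$ is
$$\int_Y\varphi_s\,(1-\mathcal L_s)^{-1}g\,dx,\qquad\varphi_s(x)=\int_0^{r(x)}e^{-st}\varphi(\phi_{L+t}x)\,dt .$$
By (5), $\|\varphi_s\|_{L^1}\le C$ on a strip about the imaginary axis, uniformly in $L$.

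Convolve $\Phi_L$ with a smooth probability density rescaled to $(0,\eta)$. By Proposition 7 we may shift the inversion contour to $\operatorname{Re}s=-\varepsilon$. Since $\Phi$ is Lipschitz, we get, for $t\ge1$,
$$\Phi(t+L)=a_L+O\big(\eta+e^{-cL}+\eta^{-C}e^{-\varepsilon t}\big),$$
where $a_L$ is the residue at $0$.

Almost every point of $Y$ lies in the basin of $\mu$. So the Cesàro limit of $\Phi$ is $\mu(\varphi)\int g$, and hence $a_L=\mu(\varphi)\int g+O(\eta+e^{-cL})$. Taking $L=t$ and $\eta=e^{-c't}$, with $c'$ small, proves (19).

Now let $\varphi,\psi$ have Lipschitz norm $1$. Then $\|\psi\cdot\varphi\circ\phi_t\|_*\le C$ uniformly in $t\ge0$, while $\|\psi\circ\phi_L\|_{C^\alpha(Y)}\le Ce^{CL}$. Three applications of (19) give
$$\begin{aligned}\mu(\psi\cdot\varphi\circ\phi_t)&=\frac1{|Y|}\int_Y\psi(\phi_Lx)\,\varphi(\phi_{L+t}x)\,dx+O(e^{-cL})\\&=\frac{\mu(\varphi)}{|Y|}\int_Y\psi(\phi_Lx)\,dx+O(e^{-cL}+e^{CL-ct})\\&=\mu(\varphi)\mu(\psi)+O(e^{-cL}+e^{CL-ct}).\end{aligned}$$
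Take $L$ to be a small multiple of $t$. This proves that **if some tower is nondegenerate, then $\mu$ is exponentially mixing**.

## 5. Degenerate towers and the proof of Theorem A

Suppose the tower is degenerate, and let $u=-\Theta_\omega$ on $Y$. Since $\Theta_{\omega a}-\Theta_\omega\circ h_a-\rho_a$ is constant,
$$r+u\circ F-u\ \text{ is constant on each }J_a.\tag{20}$$
We extend this identity to all returns.

A *transition* is a local flow holonomy $Q(z)=\phi_{T_Q(z)}z$ between open subsets of $I\times B_0$, with $T_Q\ge-1$. It covers a local $C^{1+\alpha}$ diffeomorphism $k$ of $I$. As in (2), $\vartheta=T_Q+S\circ Q-S$ depends only on $x$.

For a transition from $Y$ to $O$ put $u_Q=(u-\vartheta)\circ k^{-1}$. If $-u(x)=\psi(x)+S(x,y(x))$, then
$$-u_Q(kx)=\psi(x)+T_Q(x,y(x))+S(Q(x,y(x))).$$
By the choice of $B_0$, this shows that $-u_Q$ is locally admissible.

**Lemma 8.** *Assume the tower is degenerate.*

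1. *For every transition from $Y$ to $Y$, the function $\vartheta+u\circ k-u$ is locally constant.*
2. *The function $u$ extends continuously to $O_Y$ so that $u-u_Q$ is locally constant for every transition from $Y$ to $O_Y$. The function $\tau^*=\tau+u\circ f-u$ is constant on each of the finitely many components of $O_Y\setminus\mathcal D$.*

*Proof.* (1) The function equals $(u-u_Q)\circ k$. By Proposition 4, its derivative $D_Q$ exists almost everywhere, and it suffices to show that $D_Q=0$ almost everywhere.

At each $x$ there are only finitely many germs of transitions from $Y$ to $Y$ with $0\le\vartheta(x)<r(x)$. Let $m(x)>0$ be the least nonzero value of $|D_Q(x)|$ among them, or $1$ if there is none. This defines a measurable function almost everywhere.

Suppose $D_Q(x)\ne0$ at a point such that $x$ and $kx$ are both typical for $F$. For large $i$ define $n=n(i)$ by
$$r_n(x)\le\vartheta(x)+r_i(kx)<r_{n+1}(x).$$
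The germ $F^i\circ k\circ F^{-n}$ at $F^nx$ comes from one of the transitions defining $m(F^nx)$. By (20), the corresponding derivative is $D_Q(x)/(F^n)'(x)\neq0$. Hence $m(F^{n(i)}x)\to0$.

Each value $n$ is taken at most $r(F^nx)+1$ times, and $n(i)/i\to1$. Birkhoff's theorem then gives $\int_{\{m<\eta\}}(r+1)\xi\,dx\ge1$ for every $\eta>0$. This is impossible, since $m>0$ and $r\in L^1$.

(2) Let $Q,Q'$ be transitions from $Y$ onto the same interval in $O$. Almost every point of that interval enters $Y$ under an iterate of $f$. Composing with this iterate and using part 1, we get $(u_Q-u_{Q'})'=0$ almost everywhere. By Proposition 4(2), $u_Q-u_{Q'}$ is locally constant.

So the functions $u_Q$ glue, up to constants, on each component of $O_Y$. Applying this to $Q$ and $P\circ Q$ gives the statement about $\tau^*$. ∎

### Proof of Theorem A

*If $\mu$ is not exponentially mixing, it is integrable.* By Section 4 the tower is degenerate. Take $\Sigma=Y\times B_0$, which meets $A$, and $\chi=S+u\circ\pi$. Lemma 8(1) gives the required identity for forward returns, and backward returns are their inverses.

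*If $\mu$ is integrable, some tower is degenerate.* The orbit of a typical $x_0\in O$ crosses a compact subset of $\Sigma$ at arbitrarily large times. So for small $Y'$ there is a flow holonomy $Q_0$ from $\bar Y'\times\bar B$ to $\Sigma$. Put $e=\chi\circ Q_0+T_{Q_0}-S$.

Let $Q$ be the iterate of $P$ that covers $F$ on $J_a$. By integrability and (2), $r\circ\pi+e\circ Q-e$ is constant on $J_a\times B$. So the difference of the values of $e$ at two points of a leaf is preserved by these returns. The returns contract leaves and $e$ is uniformly continuous, so this difference is zero.

Thus $e$ is a continuous function of $x$ alone, and $\rho_w+e-e\circ h_w$ is constant for every $w$. Hence $\Theta_\omega=e(x_0)-e$ for every $\omega$.

*If a tower is degenerate, $\mu$ is not exponentially mixing.* Choose intervals $Y_1\Subset Y_2\subset Y$ and add a constant to $u$ so that $|u|\le t_0/4$ on $Y_2$. Let $\zeta$ be a Lipschitz function with values in $[0,1]$, supported in $Y_2\times B$ and equal to $1$ on $Y_1\times B_0$. For small $\eta$ define, in the flow box,
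$$\varphi_\eta(\phi_tz)=\zeta(z)\max\{0,\ 2-|t-S(z)-u(\pi z)|/\eta\},$$
and extend by zero. Then $\|\varphi_\eta\|_{C^\alpha}\le C/\eta$. Flow invariance gives $\mu(\varphi_\eta)\le C\eta$.

Let $N$ be the number of values of $\tau^*$. Its Birkhoff sum $\tau_n^*$ takes at most $(n+1)^N$ values. By ergodicity, $\nu(Y_1\cap f^{-n}Y_1)\ge\nu(Y_1)^2/2$ for infinitely many $n$. For these $n$, the sum $\tau_n^*$ equals a single number $t_n\ge n-1$ on a set $E_n\subset Y_1\cap f^{-n}Y_1$ with $\nu(E_n)\ge cn^{-N}$.

By (2), each visit of a $P$-orbit to $E_n\times B_0$ gives a time interval of length $2\eta$ on which $\varphi_\eta\cdot\varphi_\eta\circ\phi_{t_n}\ge1$. Averaging along the orbit of a $\nu$-typical point gives
$$\mu(\varphi_\eta\cdot\varphi_\eta\circ\phi_{t_n})-\mu(\varphi_\eta)^2\ge c\eta n^{-N}-C\eta^2 .$$
For $\eta=n^{-N-1}$ and large $n$, the right side is at least $cn^{-2N-1}$. Exponential mixing would bound the left side by $Cn^{2N+2}e^{-cn}$, a contradiction. ∎

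## 6. Proofs of Theorems B, C and D

### Proof of Theorem B

The tower is degenerate, so Lemma 8 applies. Let $\mathcal G$ be the set of one-sided germs $p^\pm$ of intervals contained in $O_Y$. The map $f$ acts on $\mathcal G$. Call a germ *inner* if $p\in O_Y$. Only finitely many germs are not inner.

*Every germ is a forward iterate of an inner germ.* The germs for which this fails form a finite set that contains all its preimages in $\mathcal G$. Let $N_\eta$ be the union of the corresponding half-intervals of length $\eta$. For small $\eta$, expansion gives $f^{-1}N_\eta\cap O_Y\subset N_{\eta/16}$, and so $\nu(N_\eta)\le\nu(N_{\eta/16})$. Since $\nu$ is equivalent to Lebesgue measure on $O_Y$, the set is empty.

For $\mathbf p=p^\pm\in\mathcal G$ put
$$o(\mathbf p)=\limsup_{x\to p^\pm}\frac{u(x)}{\log|x-p|}.$$
This vanishes at inner germs. Since $\tau^*$ is bounded, Lemma 1(2) gives
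$$o(f\mathbf p)=\begin{cases}(o(\mathbf p)+1/\kappa)/\beta&\text{if $p$ is singular},\\ o(\mathbf p)&\text{otherwise}.\end{cases}$$
Hence $0\le o<\infty$ on $\mathcal G$. Moreover, $o$ is nondecreasing along orbits and strictly increases at singular germs.

The flow orbit of a $\nu$-typical point accumulates on an equilibrium. So its $f$-orbit accumulates on a singular point, and $\mathcal G$ contains a singular germ. All later iterates of this germ have $o>0$, so they lie in the finite set of non-inner germs. They therefore reach a cycle. This cycle contains no singular germ, because $o$ is constant on it.

An iterate of $P$ contracts the leaf over a point $p$ of the cycle into itself. This gives a closed orbit $\Gamma$. The last singular germ before the cycle gives an equilibrium $\sigma$ with a branch of $W^u(\sigma)$ in $W^s(\Gamma)$. Both $\sigma$ and $\Gamma$ lie in $A$, because every leaf over $\bar O$ meets $A$.

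Suppose $W^s(\Gamma)$ met $Y\times B_0$. Then some transition $Q$ would take a subinterval of $Y$ onto a neighbourhood of $p$. By Lemma 8(2), $u$ would differ from the bounded function $u_Q$ by a constant on the periodic germ. This contradicts $o>0$. So $W^s(\Gamma)$ misses the open flow box of $Y\times B_0$, which meets $A$. ∎

### Proof of Theorem C

Fix $X_0\in\mathcal V$. The construction in §2.1 involves finitely many transverse crossings, so it persists for $X$ near $X_0$. The singular points move continuously, and the other points of $\mathcal D$ can be kept fixed. The components of $I\setminus\mathcal D$ then have length at least some $\delta_1>0$, uniformly in $X$.

An interval shorter than $\delta_1$ is cut at most once, and $|f'|\ge16$. So every set $O_Y$, for every such $X$, contains an interval of length $\delta_1$.

Divide $I$ into finitely many intervals $W$ of length at most $\delta_1/3$. For $X_0$, choose one tower for each ergodic acip. By Keller's theorem, almost every point enters one of their bases. So for each $W$ there are a tower, with intervals $Y_W\Subset Y_W'$, and a branch $g:Y_W'\to W$.

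Choose two distinct letters of this tower and let $g_1,g_2$ be their $N$-th powers. The fixed points of $g_1$, $g_2$ and $g_1g_2$ give closed orbits. The first two do not depend on $N$. As $N\to\infty$, the third fixed point tends to the first without being equal to it. So for large $N$ the third orbit differs from the other two.

Let $L_1,L_2,L_{12}$ be the corresponding return times. They are fixed multiples of the periods. For $X$ near $X_0$, these hyperbolic orbits persist. The maps $g,g_1,g_2$ also persist on $\bar Y_W$, with $g(\bar Y_W)\subset W$ and $g_i(\bar Y_W)\subset Y_W$.

Suppose that such an $X$ has an ergodic physical measure which is not exponentially mixing. Its set $O_Y$ contains some $W$, and hence contains $\bar Y_W$. By Lemma 8(2), the return time along $g_i$ is $L_i+u\circ g_i-u$. Therefore
$$L_{12}=L_1+L_2 .$$

Each of these finitely many equations defines a closed set of vector fields. That set has empty interior, since a small change of speed near a point of the third orbit breaks the equation. The complement of their union is open and dense near $X_0$. ∎

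### Proof of Theorem D

Take $\beta<1$ close to $1$, and let $b$ be the solution near $\sqrt2$ of $b(b-1)^\beta=2-b$. Define
$$f(x)=\operatorname{sgn}(x)\,(b|x|^\beta-1),\qquad0<|x|\le1.1 .$$
This is an expanding Lorenz map with values in $[-1,1]$. With $p=b-1$ we have
$$f(0^\pm)=\mp1,\qquad f(\pm1)=\pm p,\qquad f(\pm p)=\mp p .$$
The map $f^2$ has two full expanding branches on $(-p,p)$. So the acip of $f$ is unique and has support $[-1,1]$.

For a large constant $c_*$ put
$$u(x)=\beta^{-1}\log\big|(x^2-p^2)(x^2-1)\big|,\qquad\tau=c_*+u-u\circ f .$$
For $x\ne0$, the logarithmic singularities of both $u$ and $u\circ f$ are exactly at $\pm p$ and $\pm1$, and they cancel. Near $0$, the function $u\circ f$ is $\log|x|$ plus a smooth function of $|x|^\beta$. Hence
$$\tau(x)=-\log|x|+\psi_1(x)+\psi_2(|x|^\beta),$$
where $\psi_1$ and $\psi_2$ are smooth.

The standard construction [GW] gives a $C^\infty$ geometric Lorenz flow with quotient map $f$ and return time $-\log|x|+\text{const}$. Its eigenvalues at the equilibrium are $1$, $-\beta$ and an arbitrarily negative strong stable eigenvalue.

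Before the passage near the equilibrium, $x$ is a smooth coordinate on flow boxes. After the passage, $|x|^\beta$ is one. So, for large $c_*$, smooth changes of speed in these boxes make the return time equal to $\tau$. They can be taken independent of the strong stable coordinate, so the strong stable foliation stays smooth.

The physical measure has the equilibrium in its support. The function
$$\Phi(\phi_t(x,y))=\exp\big(2\pi i(t-u(x))/c_*\big),\qquad0\le t<\tau(x),$$
is defined almost everywhere. Since $\tau-u=c_*-u\circ f$, it satisfies $\Phi\circ\phi_t=e^{2\pi it/c_*}\Phi$. So the flow is not weakly mixing. ∎

This map is not locally eventually onto, so the example is consistent with [LMP] and [AM16].
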